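\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}

\title[Vlasov--Stokes equations from rigid spheres]{A relative entropy derivation of Vlasov--Stokes equations from rigid spheres with Brownian forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We derive the Vlasov--Fokker--Planck--Stokes and Vlasov--Stokes equations from $N$ inertial rigid spheres, with radius of order $1/N$, in a three-dimensional Stokes flow with no-slip boundary conditions. The spheres are driven by gravity and by independent Brownian forces. The noise intensity may be fixed or may vanish like a small negative power of $N$, and a repulsion of arbitrarily short range prevents contact. The inertia is of order one, the time interval is arbitrary, and the initial data are sampled from any density with a Gaussian upper bound. In particular, they need not be monokinetic. We obtain algebraic rates for the fluid velocity and for propagation of chaos in total variation on path space. The proof couples a modulated Stokes energy, which controls the flow at mesoscopic scales, with a relative entropy, which controls the particles at small scales. Lubricated collisions are allowed to occur, and we show that with high probability no sphere meets more than one other sphere.
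\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Sprays and dilute suspensions are commonly described by a kinetic equation for the particles, coupled to a fluid equation through the Stokes drag \cite{CP83,GJV04,Ham98}. Deriving such a model from the motion of rigid bodies in a viscous fluid is a long-standing problem. The fluid equation has been justified for prescribed particle configurations \cite{CH20,DGR08,Hil18}. The dynamical problem is harder, because one has to show that the motion preserves the separation on which these homogenization results rely.

The difficulty is greatest when particles at the same place have different velocities. The hydrodynamic force is then a many-body force, it is singular at contact, and close encounters cannot be avoided. The derivations known to us therefore assume that the inertia is absent or vanishing \cite{Hof18,HS1,HS2,Mec19}, or that the velocity distribution is monokinetic \cite{HMS25}.

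In this paper, we treat general velocity distributions and inertia of order one, in the presence of a Brownian force which may vanish in the limit. Consider $N$ balls $B_i=B(X_i,R)\subset\R^3$ of mass $1/N$ and radius
\[
R=\frac1{6\pi N}.
\]
Given their velocities $V_i$, the fluid velocity $u^N$ is the finite-energy solution of
\begin{equation}\label{stokes}
-\Delta u^N+\nabla p^N=0,\quad \nabla\cdot u^N=0\quad\text{outside }\bigcup_i\bar B_i,\qquad
u^N=V_i+\Omega_i\times(x-X_i)\quad\text{in }B_i.
\end{equation}
Rotational inertia is neglected, so the angular velocities $\Omega_i$ are determined by the vanishing of the torques. Let $F_i/N$ be the force exerted by the fluid on $B_i$. The states $Z_i=(X_i,V_i)$ evolve by
\begin{equation}\label{part}
dX_i=V_i\,dt,\qquad dV_i=\Big(g+F_i-\sum_{j\ne i}\nabla_{X_i}\Phi(|X_i-X_j|)\Big)dt+\sqrt{2\theta}\,dW_i.
\end{equation}
Here $g\in\R^3$ is the gravity, $\theta>0$ is the noise intensity, and the $W_i$ are independent Brownian motions. The contact potential $\Phi:(2R,\infty)\to[0,\infty)$ is smooth, vanishes on $[3R,\infty)$, and tends to $\infty$ at $2R$. It is otherwise arbitrary, and no constant below depends on it.

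The expected limit is
\begin{equation}\label{lim}
\begin{aligned}
&\pa_tf+v\cdot\nabla_xf+\nabla_v\cdot\big((g+u-v)f\big)=\theta\Delta_vf,\\
&-\Delta u+\nabla p=S:=\int_{\R^3}(v-u)f\,dv,\qquad \nabla\cdot u=0.
\end{aligned}
\end{equation}
Our results cover two regimes:
\begin{itemize}
\item {\bf Brownian regime.} For fixed $\theta>0$, the system \eqref{stokes}--\eqref{part} converges to the Vlasov--Fokker--Planck--Stokes system \eqref{lim}.
\item {\bf Vanishing noise regime.} For $N^{-1/3000}\le\theta\to0$, it converges to the Vlasov--Stokes system, that is, to \eqref{lim} with $\theta=0$.
\end{itemize}

\subsection{Functional frameworks}

The proof follows the strategy used by Choi and Jung \cite{CJ25} for macroscopic limits of Vlasov--Fokker--Planck equations. They control together a relative entropy, which measures the microscopic deviation from a reference state, and a modulated interaction energy, which measures the error in the field. The friction provides a dissipation, which they convert into stability in a weak distance. We introduce the counterparts of these objects for suspensions.

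\subsubsection{Relative entropy}
For probability measures $P\ll Q$, we set
\[
\mathscr H[P|Q]:=\int\log\frac{dP}{dQ}\,dP,\qquad \|P-Q\|_{\rm TV}:=\sup_A|P(A)-Q(A)|.
\]
We use these quantities on path space. The reference state is the law $\bar P$ on $C([0,T];\R^6)$ of the process
\begin{equation}\label{mckean}
d\bar X=\bar V\,dt,\qquad d\bar V=(g+u(t,\bar X)-\bar V)\,dt+\sqrt{2\theta}\,dW,
\end{equation}
where $u$ is the velocity field in \eqref{lim}.

\subsubsection{Modulated Stokes energy}
Let $\cV$ be the Hilbert space of divergence-free fields in $L^6(\R^3)$ with gradient in $L^2(\R^3)$, with scalar product $(w,\varphi):=\int\nabla w:\nabla\varphi\,dx$. Let
\[
\cO(x)=\frac1{8\pi}\Big(\frac{\mathbb I_3}{|x|}+\frac{x\otimes x}{|x|^3}\Big)
\]
be the Oseen tensor. We fix a smooth even probability density $\chi$ supported in the unit ball, and put $\chi_\lambda=\lambda^{-3}\chi(\cdot/\lambda)$ and $\cO_\lambda=\chi_\lambda\star\chi_\lambda\star\cO$. Then
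\begin{equation}\label{oseen}
|\cO_\lambda(x)|\le C\lambda^{-1},\qquad |\cO(x)-\cO_\lambda(x)|\le C\min\{|x|^{-1},\lambda^2|x|^{-3}\}.
\end{equation}
For a finite vector measure $\nu$, which will be the difference between the microscopic and the mean drag, we define
\begin{equation}\label{defP}
z:=\cO\star\chi_\lambda\star\nu,\qquad \psi:=\chi_\lambda\star z,\qquad \mathscr P[\nu]:=\|\nabla z\|_{L^2}^2=\int\psi\cdot d\nu.
\end{equation}
This is the analogue of the modulated $\dot H^{-1}$ energy. The Sobolev and H\"older inequalities give, for every $z\in\cV$,
\begin{equation}\label{sob}
\|\chi_\lambda\star z\|_{L^\infty}\le C\lambda^{-1/2}\|\nabla z\|_{L^2}.
\end{equation}

\subsubsection{Bounded Lipschitz distance}
We write ${\rm d}_{\rm BL}(\mu,\mu')$ for the supremum of $\int\varphi\,d(\mu-\mu')$ over $\|\varphi\|_{L^\infty}+{\rm Lip}(\varphi)\le1$, and $\mu^N_t=\frac1N\sum_i\delta_{Z_i(t)}$ for the empirical measure.

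\subsection{Main results}

Throughout, the initial probability density satisfies
\begin{equation}\label{init}
0\le f^{\rm in}(x,v)\le Ae^{-\kappa(|x|^2+|v|^2)}\quad\text{for some }A>0,\ \kappa\in(0,1/2].
\end{equation}
Constants $C$ may depend on $T$, $g$, $A$ and $\kappa$, but not on $N$, $\theta$ or $\Phi$.

\begin{definition}\label{def_reg}
A pair $(f,u)$ is a regular solution of \eqref{lim} on $[0,T]$ if $u\in L^\infty(0,T;\cV\cap W^{1,\infty})$, $f(t)$ is the law at time $t$ of the process \eqref{mckean} with initial law $f^{\rm in}$, and $u=\cO\star S$.
\end{definition}

By Appendix \ref{app}, for each $\theta\in[0,1]$ there is a unique global regular solution $(f^\theta,u^\theta)$. Uniformly in $\theta\in[0,1]$ and $t\le T$, it satisfies
\begin{equation}\label{reg}
\|u^\theta(t)\|_{W^{1,\infty}}\le C,\qquad f^\theta(t,x,v)\le Ce^{-(|x|^2+|v|^2)/C}.
\end{equation}

The particles are initially distributed according to $(f^{\rm in})^{\otimes N}$, conditioned on the closed balls being disjoint. As long as they remain disjoint, $(F_i)_i$ is linear in $(V_i)_i$, with coefficients that are locally Lipschitz in the positions. Since $\sum_iF_i\cdot V_i\le0$, the energy $\frac12\sum_i|V_i|^2+\sum_{i<j}\Phi(|X_i-X_j|)$ prevents explosion and contact. Hence \eqref{part} has a unique global strong solution.

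\subsubsection{Brownian regime}
Formally, an isolated sphere feels the drag $F_i\approx6\pi RN(u(X_i)-V_i)=u(X_i)-V_i$, and it acts on the fluid as a point force $-F_i/N$. This leads to \eqref{lim}. However, a count of cross sections predicts about $N^2R^2\sim1$ collisions per unit time. During a collision the drag law fails, and lubrication changes the velocities by an amount of order one. The first theorem shows that these events do not affect the limit.

\begin{theorem}[Vlasov--Fokker--Planck--Stokes limit]\label{thm1}
Let $T>0$ and assume \eqref{init}. There are $C$ and $N_0$ such that the following holds for all $N\ge N_0$ and $N^{-1/3000}\le\theta\le1$. For every $1\le k\le N$, the law $P^{N,k}$ of the paths $(Z_1,\dots,Z_k)$ on $[0,T]$ satisfies
\begin{equation}\label{tv}
\|P^{N,k}-\bar P^{\otimes k}\|_{\rm TV}\le C\sqrt k\,N^{-1/600},
\end{equation}
where $\bar P$ is the law of \eqref{mckean} with $u=u^\theta$ and initial law $f^{\rm in}$. Moreover, with probability at least $1-CN^{-1/300}$:
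\begin{enumerate}[label=(\roman*)]
\item for every unit ball $K\subset\R^3$, we have $\|u^N-u^\theta\|_{L^2((0,T)\times K)}\le CN^{-1/1500}$;
\item during $[0,T]$, each centre comes within distance $N^{-1+1/300}$ of at most one other centre, and at most $2N^{1/75}$ centres do so.
\end{enumerate}
\end{theorem}

\subsubsection{Vanishing noise regime}
Since the constants are uniform in $\theta$, the noise can be removed in the limit.

\begin{theorem}[Vlasov--Stokes limit]\label{thm2}
Under the assumptions of Theorem \ref{thm1},
\[
\sup_{0\le t\le T}\E\,{\rm d}_{\rm BL}\big(\mu^N_t,f^0(t)\big)\le C\sqrt\theta.
\]
With probability at least $1-CN^{-1/300}$, we also have $\|u^N-u^0\|_{L^2((0,T)\times K)}\le C\sqrt\theta$ for every unit ball $K$. In particular, if $N^{-1/3000}\le\theta\to0$, the particle system converges to the solution $(f^0,u^0)$ of the Vlasov--Stokes system.
\end{theorem}

\begin{remark}
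The noise is essential to the proof, and the case $\theta=0$ at the particle level remains open. We also do not treat rotational inertia, fluid inertia, or Brownian forces correlated through the resistance matrix. The exponents have not been optimized. The proof applies without change to spheres that are constrained not to rotate.
\end{remark}

\begin{remark}
The potential $\Phi$ serves only to make the dynamics global, and it may be supported in an arbitrarily thin layer. Both theorems apply to $\Phi=0$ whenever that dynamics is almost surely free of contact. For deterministic spheres, absence of contact follows from lubrication \cite{HSa23}.
\end{remark}

\subsection{Novelty and contributions}

\subsubsection{Suspensions of rigid spheres}
The Brinkman force in \eqref{lim} was derived for prescribed configurations in \cite{DGR08,Hil18}, and for random ones in \cite{CH20}. For inertialess spheres, H\"ofer \cite{Hof18} and Mecherbet \cite{Mec19} obtained the transport--Stokes system. H\"ofer and Schubert \cite{HS1,HS2} allowed an inertia that vanishes as $N\to\infty$, and justified the Vlasov--Stokes system as an approximation in that regime.

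The closest work is that of H\"ofer, Mecherbet and Schubert \cite{HMS25}. They derive the monokinetic Vlasov--Stokes equations with non-vanishing inertia and without noise, for a time limited by the Lipschitz norm of the initial velocity profile. With noise, Flandoli, Leocata and Ricci \cite{FLR21} obtained the two-dimensional Navier--Stokes--Vlasov--Fokker--Planck system from point particles with a prescribed, mollified drag. A formal derivation from a Boltzmann mixture is given in \cite{BDGR18}.

To our knowledge, Theorems \ref{thm1} and \ref{thm2} are the first derivations of \eqref{lim} from rigid spheres with inertia of order one and general velocity distributions.

\subsubsection{Singular mean-field limits}
Second-order systems with singular pairwise forces have been treated by hierarchies and by duality \cite{BDJ24,BJS22,DJ26,FW26,NN26}. In particular, \cite{BDJ24} covers square-integrable phase-space kernels. These results do not apply to \eqref{stokes}, where the force is not a sum of pair forces and the friction matrix blows up at contact.

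\subsubsection{Method}
From \cite{CJ25} we take the joint control of relative entropy and modulated energy, an idea which also underlies \cite{BJW23} and builds on \cite{Ser20}. Here the two quantities feed each other. The modulated energy bounds the error in the drag. Divided by $\theta$, this error bounds the relative entropy of each particle. The entropy bound makes clusters unlikely, and the absence of clusters validates the drag law on which the energy estimate rests.

We also use the following known tools:
\begin{itemize}
\item the synchronous coupling \cite{Szn91}, and continuation arguments along trajectories \cite{HJ15,LP17};
\item a Girsanov transform of finitely many particles, as in \cite{JTT18};
\item an $\dot H^{-1}$ estimate in the spirit of \cite{Loe06};
\item a classification of close encounters, which in a different form appears in \cite{Gra19}.
\end{itemize}

The new point is the treatment of collisions, for which no lubrication asymptotics are needed. By symmetry, the total force on two nearby spheres is bounded uniformly in the gap, so their centre of mass is a diffusion with controlled drift. We allow the two spheres to separate at an arbitrary time and with an arbitrary velocity. Even so, the noise makes a second collision unlikely.

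\subsection{Organization of paper}
Section \ref{sec_pre} collects estimates on Stokes flows and on degenerate diffusions. Section \ref{sec_stab} proves the relative entropy and modulated energy estimates up to a stopping time. Section \ref{sec_lim} shows that this time is $T$ with high probability, and proves the theorems. Appendix \ref{app} treats the limit system.

From now on,
\[
\e=\frac1{300},\qquad\eta=\frac\e{20},\qquad L=\log N,\qquad N^{-\e/10}\le\theta\le1,
\]
the integer $N$ is large, and $(f,u)=(f^\theta,u^\theta)$.

\section{Preliminaries}\label{sec_pre}

\subsection{Stokes flows around one or two spheres}

The field $u^N$ minimizes $\|\nabla\cdot\|_{L^2}$ among the elements of $\cV$ that are rigid on each $B_i$ with translation velocity $V_i$. The forces are characterized by
\begin{equation}\label{EL}
(u^N,\varphi)=-\frac1N\sum_iF_i\cdot\xi_i\quad\text{if }\varphi\in\cV\text{ and }\varphi=\xi_i+\omega_i\times(x-X_i)\text{ on each }B_i.
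\end{equation}
Cutting off a local vector potential gives a bounded linear map $T_i:\cV\to\cV$ with $T_i\varphi=\varphi$ on $B_i$ and $T_i\varphi=0$ on the other balls. Define $u_i\in\cV$ by $(u_i,\varphi)=(u^N,T_i\varphi)$. By \eqref{EL}, we have $u^N=\sum_iu_i$, and $(u_i,\varphi)$ depends only on $\varphi|_{B_i}$. It equals $-F_i\cdot\xi_i/N$ when $\varphi$ is rigid on $B_i$ with translation velocity $\xi_i$.

For a set $I$ of one or two indices, let $X_I=\{X_i:i\in I\}$ and
\[
u_I=\sum_{i\in I}u_i,\qquad u^I=u^N-u_I,\qquad a_I=\sqrt N\,\|\nabla u_I\|_{L^2},
\]
\[
[\varphi]_I=\sup_{{\rm dist}(x,X_I)<8R}\big(|\varphi(x)|+R|\nabla\varphi(x)|\big),\qquad U_I=[u^I]_I.
\]

\begin{lemma}\label{lem_st}
Suppose that all other centres are at distance at least $24R$ from $X_I$. Let $x$ satisfy $d:={\rm dist}(x,X_I)\ge16R$. The following estimates hold with absolute constants, uniformly in the gap between the spheres of $I$.
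\begin{enumerate}[label=(\roman*)]
\item $|u_I(x)|+d\,|\nabla u_I(x)|\le Ca_I/(Nd)$.
\item $\sum_{i\in I}F_i\cdot V_i\le-\frac12a_I^2+CU_I^2$.
\item If $I=\{i\}$, then $|F_i|\le Ca_I$, $a_I\le C(|V_i|+U_I)$, and
\[
F_i=\frac1{|\pa B_i|}\int_{\pa B_i}u^I-V_i,\qquad\Big|u_i(x)+\frac1N\cO(x-X_i)F_i\Big|\le\frac{CRa_I}{Nd^2}.
\]
\item If $I=\{i,j\}$, then $|F_i+F_j|\le C(|V_i|+|V_j|+U_I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The spheres of $I$ are covered by one or two balls of radius at most $3R$, whose doubles are disjoint and lie within distance $8R$ of $X_I$. Indeed, for a pair we take the ball of radius $3R$ around the midpoint if $|X_i-X_j|\le4R$, and the spheres themselves otherwise.

Let $\varphi$ be $C^1$ and divergence-free on the $8R$-neighbourhood of $X_I$. On a doubled ball with centre $x_0$, it is the curl of
\[
\int_0^1t\,\varphi(x_0+t(x-x_0))\times(x-x_0)\,dt.
\]
Cutting off this potential gives $\tilde\varphi\in\cV$, equal to $\varphi$ on the spheres of $I$, with
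\begin{equation}\label{cut}
\|\nabla\tilde\varphi\|_{L^2}\le CN^{-1/2}[\varphi]_I,\qquad\text{hence}\qquad|(u_I,\tilde\varphi)|\le CN^{-1}a_I[\varphi]_I.
\end{equation}

For a unit vector $\xi$, we have $u_I(x)\cdot\xi=(u_I,\tilde\varphi)$ with $\varphi=\cO(x-\cdot)\xi$. This and its derivative in $x$ give (i). Next,
\[
-\frac1N\sum_{i\in I}F_i\cdot V_i=(u_I,u^N)=\frac{a_I^2}N+(u_I,u^I),
\]
and \eqref{cut} bounds the last term by $Ca_IU_I/N$. This gives (ii).

Let $I=\{i\}$. Taking $\varphi$ constant in \eqref{cut} gives $|F_i|\le Ca_I$, and then (ii) gives the bound on $a_I$. Taking $\varphi=(\cO(x-\cdot)-\cO(x-X_i))\xi$ gives the expansion of $u_i$. Let $w$ be the flow around $B_i$ alone, translating with velocity $\xi$. Its surface traction is uniform, so that
\[
(w,\varphi)=\frac{6\pi R}{|\pa B_i|}\,\xi\cdot\int_{\pa B_i}\varphi\quad\text{for }\varphi\in\cV.
\]
Choose $\varphi=u_i=u^N-u^I$. Since $(u_i,w)=-F_i\cdot\xi/N$ and $6\pi R=1/N$, we obtain the formula for $F_i$, which is Fax\'en's law.

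Finally, let $I=\{i,j\}$, and let $w$ be the flow around these two spheres alone, with both translation velocities equal to the unit vector $\xi$. By minimality and \eqref{cut}, $\|\nabla w\|_{L^2}\le CN^{-1/2}$. The field $w(X_i+X_j-\cdot)$ solves the same minimization problem, so it equals $w$. Therefore the forces on the two spheres in the flow $w$ have a common value $F^w$. Testing with a cut-off constant field bounds their sum, so $|F^w|\le C$. Using \eqref{cut} once more,
\[
-\frac1N(F_i+F_j)\cdot\xi=(u_I,w)=(w,u^N)-(w,u^I)=-\frac1NF^w\cdot(V_i+V_j)+O\Big(\frac{U_I}N\Big).
\]
This proves (iv).
\end{proof}

\subsection{Change of measure and hitting probabilities}

We work on a filtered probability space satisfying the usual conditions. Let $B$ be a Brownian motion, and let $h$ be progressively measurable with $\int|h|^2dt\le M$ almost surely. By Girsanov's theorem, $B+\int h\,dt$ is a Brownian motion under an equivalent measure $\mathbb Q$, which agrees with $\bP$ on $\cF_0$. We have
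\begin{equation}\label{girs}
\mathscr H[\bP|\mathbb Q]=\frac12\E\int|h|^2dt,\qquad\bP(E)\le e^{M/(2\eta)}\,\mathbb Q(E)^{1-\eta}\quad\text{for every event }E.
\end{equation}
The second bound follows from H\"older's inequality and $\E_{\mathbb Q}(d\bP/d\mathbb Q)^p\le e^{p(p-1)M/2}$ with $p=1/\eta$. It also holds conditionally on $\cF_0$.

The next lemma states that a particle with controlled acceleration cannot aim at a small target.

\begin{lemma}\label{lem_hit}
Let $\sigma\le\sigma'\le T$ be stopping times, and let $c\in[2,4]$. Suppose that on $[\sigma,\sigma']$ an adapted process in $\R^3\times\R^3$ satisfies
\[
d\xi=\omega\,dt,\qquad d\omega=\beta\,dt+\sqrt{c\theta}\,dB,\qquad|\beta|\le L^3+\beta',\qquad\int_\sigma^{\sigma'}|\beta'|^2dt\le\theta.
\]
For $r\ge1/N$, let $p(s)$ be the probability, conditional on $\cF_\sigma$, that $|\xi(t)|\le r$ for some $t\in[\sigma+s,\sigma']$.
\begin{enumerate}[label=(\roman*)]
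\item For every $\cF_\sigma$-measurable $s>0$, we have $p(s)\le N^\e r^2s^{-3}$.
\item If $|\omega|\le2L^2$ and $|\xi(\sigma)|\ge2r$, then $p(0)\le N^{2\e}r^2|\xi(\sigma)|^{-3}$.
\item If $\xi(\sigma)\cdot\omega(\sigma)\ge0$ and $2r\le|\xi(\sigma)|\le1$, then $p(0)\le N^{2\e}r^2|\xi(\sigma)|^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the process with $\beta=0$ after $\sigma'$, shift time so that $\sigma=0$, and condition on $\cF_\sigma$. Outside an event of probability $N^{-10}$, we have $|B(t)|\le L(t+1/N)^{1/2}$ for $t\le2T$. Then
\begin{equation}\label{ball}
|\omega(t)-\omega(0)|\le CL^3(t+1/N)^{1/2},\qquad|\xi(t)-\xi(0)-t\omega(0)|\le CL^3(t+1/N)^{3/2}.
\end{equation}

For (i), we may assume $r^{2/3}\le s\le T$. Fix $s_k=2^ks\le T$ and set $q=rs_k^{-3/2}$, so that $1/(CN)\le q\le1$. Under \eqref{ball}, a hit during $[s_k,2s_k]$ can occur only in the deterministic interval
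\[
J=\{t\in[s_k,2s_k]:|\xi(0)+t\omega(0)|\le CL^3s_k^{3/2}\}.
\]
Since $|J|\le s_k$ and $|J||\omega(0)|\le CL^3s_k^{3/2}$, we have $|J|\sup_J|\omega|\le CL^3s_k^{3/2}$. Thus there are at most $CL^3/q$ equally spaced deterministic times $t_m\in J$ such that a hit implies $|\xi(t_m)|\le2r$ for some $m$.

Put $\Delta=\theta s_kL^{-6}$. On $[t_m-\Delta,t_m]$ we have $\int|\beta|^2dt\le C\theta$, so we may remove the drift there by \eqref{girs} with $M=C$. Under the new measure, and given $\cF_{t_m-\Delta}$, the variable $\xi(t_m)$ is Gaussian with covariance $\frac c3\theta\Delta^3\,\mathbb I_3$. Hence
\[
\bP(|\xi(t_m)|\le2r)\le C\big(L^{27}\theta^{-6}q^3\big)^{1-\eta}\le CL^{27}N^{3\e/5+3\eta}q^3.
\]
Summing over $m$ and $k$ gives $p(s)\le CL^{30}N^{3\e/4}r^2s^{-3}+N^{-10}$, which proves (i).

In case (ii), a hit takes time at least $|\xi(0)|/(4L^2)$. In case (iii), we have $|\xi(0)+t\omega(0)|\ge|\xi(0)|$ for $t\ge0$. Under \eqref{ball}, a hit therefore takes time at least $|\xi(0)|^{2/3}/(CL^2)$. Both claims now follow from (i).
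\end{proof}

\section{Quantitative stability via relative entropy and modulated energy}\label{sec_stab}

\subsection{Reference particles and the stopping time}\label{ssec_stop}

Let $\bar Z_i=(\bar X_i,\bar V_i)$ solve \eqref{mckean} with Brownian motion $W_i$ and independent initial data of law $f^{\rm in}$. If the closed balls of radius $R$ around the $\bar X_i(0)$ are disjoint, we take $Z_i(0)=\bar Z_i(0)$. Otherwise we draw $(Z_i(0))_i$ independently from the conditioned law. In this way the particle system has the prescribed initial law.

We use the parameters
\[
n=N^{4\e},\qquad\lambda=N^{-\e/2},\qquad\ell=N^{-1+\e},
\]
and the increasing sequence of lengths
\[
r_1=N^{-\frac{19}{20}},\quad r_2=N^{-\frac9{10}},\quad r_3=N^{-\frac{11}{20}},\quad r_4=N^{-\frac7{20}},\quad r_5=N^{-\frac13},\quad r_6=N^{-\frac15}.
\]
Note that $R\ll\ell\ll r_1$.

Initially every particle is \emph{fresh}. When two fresh particles come within distance $\ell$, they \emph{meet}, cease to be fresh, and form a \emph{pair}. When the distance between them first reaches $r_2$, the pair is dissolved, and both particles are \emph{released} for all later times. A \emph{body} is a fresh particle, a released particle, or a pair. The first two kinds are called \emph{single}. The position of a pair is its midpoint.

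Let $\cI=\cI(t)$ be the set of fresh particles. Define $z$, $\psi$ and $\mathscr P$ by \eqref{defP} with
\[
\nu=-\frac1N\sum_{j\in\cI}F_j\,\delta_{X_j}-S\,dx,
\]
and set
\[
\mathsf a^2=\sum_{I\text{ pair}}a_I^2,\qquad a_*=\max_{I\text{ single}}a_I.
\]

We impose the following conditions at time $t$.
\begin{enumerate}[label=(R\arabic*)]
\item $|V_i|<L^2$ for all $i$.
\item $\int_0^t\|\psi\|_{L^\infty}^2ds<N^{-9\e/8}$ and $\int_0^t\mathsf a^2ds<N^{5\e}$.
\item Every closed ball of radius $r_5$ contains fewer than $N^{\e/10}$ fresh particles.
\item If a meeting occurs at time $t$, then $t>2r_6$, no other meeting occurs in $[t-2r_6,t]$, and fewer than $n$ meetings occur in $[0,t]$. Moreover, the new pair is farther than $r_4$ from every other particle, and farther than $r_6$ from every other non-fresh particle.
\item Two bodies that are not both fresh are farther apart than $r_1$ if both are single, than $r_3$ if exactly one is a pair, and than $r_5$ if both are pairs.
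\end{enumerate}
Let $\tau$ be the minimum of $T$ and the first time at which one of these conditions fails. If two of the points $\bar X_i(0)$ are within distance $\ell$, we count this as a meeting at time $0$, so that $\tau=0$.

If all the conditions hold at some time, they hold for a short time afterwards. Hence $\tau$ is a stopping time, and on $\{\tau<T\}$ one of the conditions fails at time $\tau$.

For $t<\tau$, there are at most $2n$ non-fresh particles. Particles in different bodies are at distance at least $\ell$, and at least $r_1$ unless both are fresh. In particular, Lemma \ref{lem_st} applies to every body, and the contact potential acts only inside pairs. By (R3),
\begin{equation}\label{count}
\#\{j\in\cI:|X_j-x|\le s\}\le CN^{1+\e/10}s^3\quad\text{for all }x\in\R^3,\ s\ge r_5.
\end{equation}

\subsection{Reduction to the Stokes drag}

Set
\[
e:=L^4N^{-9\e/10}(1+\|\psi\|_{L^\infty})+N^{-10\e}\mathsf a.
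\]
By (R2),
\begin{equation}\label{eint}
\int_0^\tau e^2\,dt\le N^{-7\e/4}.
\end{equation}

\begin{proposition}\label{prop_drag}
Let $t<\tau$. For every body $I$, every $i\in I$ and every $x$ with $|x-X_i|<8R$,
\begin{equation}\label{amb}
|u^I(x)-u(X_i)-\psi(X_i)|+R|\nabla u^I(x)|\le e.
\end{equation}
Consequently,
\begin{equation}\label{Ua}
U_I\le C+\|\psi\|_{L^\infty}+e,\qquad a_*\le C(L^2+\|\psi\|_{L^\infty}+e),
\end{equation}
and every fresh particle satisfies
\begin{equation}\label{drag}
|F_i+V_i-u(X_i)-\psi(X_i)|\le e.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{reg}, $S$ is bounded in $L^1\cap L^\infty$. So \eqref{oseen} gives $\|u-\cO_\lambda\star S\|_{L^\infty}\le CL\lambda^2$, and
\begin{equation}\label{upsi}
u(y)+\psi(y)=-\frac1N\sum_{j\in\cI}\cO_\lambda(y-X_j)F_j+O(L\lambda^2)\quad\text{for all }y\in\R^3.
\end{equation}
We compare this sum, at $y=X_i$, with $u^I(x)$. If $i$ is fresh, the term $j=i$ is at most $Ca_*/(N\lambda)$. For $j\in\cI\setminus I$ and $d_j=|X_i-X_j|\ge\ell$, Lemma \ref{lem_st} and \eqref{oseen} give
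\[
\Big|u_j(x)+\frac1N\cO_\lambda(X_i-X_j)F_j\Big|+R|\nabla u_j(x)|\le\frac{Ca_*}N\Big(\frac R{d_j^2}+\min\Big\{\frac1{d_j},\frac{\lambda^2}{d_j^3}\Big\}\Big).
\]
We sum over $j$ in three ranges:
\begin{itemize}
\item by (R3), the terms with $d_j\le r_5$ contribute at most $Ca_*N^{\e/10}/(N\ell)$;
\item by \eqref{count}, those with $r_5<d_j\le1$ contribute at most $Ca_*N^{\e/10}(R+L\lambda^2)$;
\item the others contribute at most $Ca_*(R+\lambda^2)$.
\end{itemize}
By Lemma \ref{lem_st} (i), the non-fresh bodies other than $I$ contribute at most $Cn(a_*+\mathsf a)/(Nr_1)=CN^{-11\e}(a_*+\mathsf a)$.

Let $e_0$ be the supremum of the left side of \eqref{amb} over $I$, $i$ and $x$. We have shown that
\[
e_0\le CLN^{-9\e/10}(1+a_*)+CN^{-11\e}\mathsf a.
\]
On the other hand, $U_I\le C+\|\psi\|_{L^\infty}+e_0$. By Lemma \ref{lem_st} (iii) and (R1), this gives $a_*\le C(L^2+\|\psi\|_{L^\infty}+e_0)$. Inserting the last bound and absorbing $e_0$, we obtain $e_0\le e$. This proves \eqref{amb} and \eqref{Ua}, and \eqref{drag} follows from Fax\'en's law.
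\end{proof}

\subsection{Relative entropy estimate}

The drift of a colliding sphere is too singular for an entropy bound. We therefore modify each path from its first meeting on. Let $\sigma_i$ be the minimum of $\tau$ and the time at which $i$ ceases to be fresh. Put
\[
b_i=\big(F_i+V_i-u(X_i)\big)\mathbf 1_{\{t<\sigma_i\}},
\]
and let $\tilde Z_i=(\tilde X_i,\tilde V_i)$ solve
\[
d\tilde X_i=\tilde V_i\,dt,\qquad d\tilde V_i=(g+u(t,\tilde X_i)-\tilde V_i+b_i)\,dt+\sqrt{2\theta}\,dW_i,\qquad\tilde Z_i(0)=\bar Z_i(0).
\]
On $\{\tau>0\}$, we have $\tilde Z_i=Z_i$ on $[0,\sigma_i]$. By \eqref{drag}, \eqref{eint} and (R2), almost surely
\begin{equation}\label{bint}
\int_0^T|b_i|^2dt\le4N^{-9\e/8}\le\theta N^{-\e}.
\end{equation}
Since $u$ is Lipschitz, Gr\"onwall's lemma gives
\begin{equation}\label{close}
\sup_{s\le t}|\tilde Z_i(s)-\bar Z_i(s)|^2\le C\int_0^t|b_i|^2ds\le\lambda^2.
\end{equation}

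\begin{proposition}\label{prop_ent}
Let $\tilde P^k$ be the law of the paths $\tilde Z_i$ for any $k$ distinct indices. Then
\[
\mathscr H[\tilde P^k|\bar P^{\otimes k}]\le kN^{-\e},\qquad\tilde P^k(E)\le C^k\,\bar P^{\otimes k}(E)^{1-\eta}
\]
for every Borel set $E$ of paths.
\end{proposition}

\begin{proof}
Apply \eqref{girs} to the $k$ Brownian motions concerned, with $h=(b_i/\sqrt{2\theta})_i$. By \eqref{bint}, we may take $M=kN^{-\e}$. Under $\mathbb Q$, these $k$ processes solve \eqref{mckean} with independent Brownian motions and independent initial data, so their law is $\bar P^{\otimes k}$. The claims follow, since relative entropy does not increase under measurable maps.
\end{proof}

\subsection{Modulated energy estimate}

Write $\mathsf w(x,v)=v-u(t,x)$. We measure the density and the fluctuations of the reference sample by
\[
m(t,x)=\frac1{N\lambda^3}\sum_j(1+|\bar V_j|^2)\mathbf 1_{\{|\bar X_j-x|\le2\lambda\}}
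\]
and
\[
\Gamma(t)=\sup_{\varphi\in\cV,\ \|\nabla\varphi\|_{L^2}\le1}\Big(\frac1N\sum_j\mathsf w(\bar Z_j)\cdot(\chi_\lambda\star\varphi)(\bar X_j)-\int S\cdot(\chi_\lambda\star\varphi)\,dx\Big).
\]

\begin{lemma}\label{lem_ref}
There are a constant $C_0$ and an event $\Omega_0$ with $\bP(\Omega_0^c)\le CN^{-1/3}$ on which
\[
\max_j\sup_{t\le T}|\bar V_j|\le L,\qquad\sup_{t\le T,\,x\in\R^3}m\le C_0,\qquad\int_0^T\Gamma^2dt\le N^{-1/2},\qquad\max_j\sup_{t\le\tau}\Big|\int_0^tV_j\cdot dW_j\Big|\le L^3.
\]
\end{lemma}

\begin{proof}
By Gaussian tail bounds, outside an event of probability $N^{-1}$ we have, for all $j$, $|\bar X_j|+|\bar V_j|\le L$ on $[0,T]$ and $|\bar V_j(t)-\bar V_j(t')|\le1$ for $|t-t'|\le1/N$. It then suffices to bound $m$ at $O(N^2)$ grid points $(t,x)$, with $2\lambda$ replaced by $3\lambda$ and with the weights truncated at $1+L^2$. The summands are independent, and by \eqref{reg} their mean is at most $C\lambda^3$. Hoeffding's inequality bounds the probability of failure at each grid point by $\exp(-N\lambda^6/(CL^4))$.

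Next, $\Gamma(t)$ is the norm of the average of $N$ independent centred elements of the Hilbert space $\cV^*$. By \eqref{sob}, $\E\,\Gamma(t)^2\le C/(N\lambda)$, and Markov's inequality gives the third bound.

Finally, the stopped martingales have quadratic variation at most $TL^4$. Each exceeds $L^3$ in absolute value with probability at most $2e^{-L^2/(2T)}$.
\end{proof}

\begin{proposition}\label{prop_mod}
On $\Omega_0$,
\begin{equation}\label{modest}
\int_0^\tau\mathscr P\,dt\le CN^{-7\e/4}.
\end{equation}
Moreover, on $\Omega_0\cap\{\tau>0\}$, conditions {\rm(R1)} and {\rm(R2)} hold at time $\tau$.
\end{proposition}

\begin{proof}
Define the drag dissipation and the mean square displacement by
\[
\mathscr D=\frac1N\sum_{j\in\cI}|\psi(X_j)|^2,\qquad\mathscr W=\frac1N\sum_{j=1}^N|\tilde Z_j-\bar Z_j|^2.
\]
Let $t<\tau$. By \eqref{drag}, $-F_j=\mathsf w(Z_j)-\psi(X_j)+O(e)$ for $j\in\cI$. Inserting this in $\mathscr P=\int\psi\cdot d\nu$ gives
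\[
\mathscr P+\mathscr D\le e\sqrt{\mathscr D}+J_1+J_2+J_3,
\]
where
\begin{align*}
J_1&=\frac1N\sum_{j\in\cI}\big(\mathsf w(Z_j)-\mathsf w(\bar Z_j)\big)\cdot\psi(X_j),\\
J_2&=\frac1N\sum_{j\in\cI}\mathsf w(\bar Z_j)\cdot\big(\psi(X_j)-\psi(\bar X_j)\big),\\
J_3&=\frac1N\sum_{j\in\cI}\mathsf w(\bar Z_j)\cdot\psi(\bar X_j)-\int S\cdot\psi\,dx.
\end{align*}
Since $\mathsf w$ is Lipschitz and $Z_j=\tilde Z_j$ for $j\in\cI$, we have $J_1\le C\sqrt{\mathscr W\mathscr D}$. By \eqref{close} and $\psi=\chi_\lambda\star z$,
\[
|\psi(X_j)-\psi(\bar X_j)|\le C|X_j-\bar X_j|\Big(\lambda^{-3}\int_{B(\bar X_j,2\lambda)}|\nabla z|^2dx\Big)^{1/2}.
\]
The Cauchy--Schwarz inequality then yields
\[
J_2\le C\sqrt{\mathscr W}\Big(\int m|\nabla z|^2dx\Big)^{1/2}\le C\sqrt{\mathscr W\mathscr P}.
\]
Completing the sum in $J_3$ with the at most $2n$ missing indices, and using \eqref{sob}, we get
\[
J_3\le\big(\Gamma+CnLN^{-1}\lambda^{-1/2}\big)\sqrt{\mathscr P}.
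\]
Young's inequality now gives
\[
\mathscr P+\mathscr D\le C(\mathscr W+e^2+\Gamma^2+N^{-1}).
\]
On the other hand, \eqref{close} and \eqref{drag} give $\mathscr W(t)\le C\int_0^t(\mathscr D+e^2)\,ds$. Gr\"onwall's lemma and \eqref{eint} prove \eqref{modest}. By \eqref{sob},
\[
\int_0^\tau\|\psi\|_{L^\infty}^2dt\le CN^{-5\e/4}<N^{-9\e/8}.
\]

It remains to bound the velocities and $\mathsf a$. By \eqref{close}, a particle has speed at most $L+1$ up to time $\sigma_i$. Suppose that $i$ and $j$ meet at a time $\sigma<\tau$. Let $I=\{i,j\}$ and
\[
\mathscr K=\tfrac12(|V_i|^2+|V_j|^2)+\Phi(|X_i-X_j|),
\]
so that $\mathscr K(\sigma)\le(L+1)^2$. We apply It\^o's formula, using Lemma \ref{lem_st} (ii) for the pair while it exists, and for each of its particles afterwards. By \eqref{Ua}, \eqref{eint} and (R2), the terms containing the ambient flow integrate to at most $C$. Gravity and the It\^o correction contribute at most $CL^2$, and the martingales at most $CL^3$. Thus
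\[
\mathscr K(t)+\frac12\int_\sigma^ta_I^2\,\mathbf 1_{\{I\text{ is a pair}\}}\,ds\le CL^3\quad\text{for }\sigma\le t\le\tau.
\]
Hence all speeds are at most $CL^{3/2}<L^2$, and $\int_0^\tau\mathsf a^2dt\le CnL^3<N^{5\e}$.
\end{proof}

\section{Quantitative limits: Brownian and vanishing noise regimes}\label{sec_lim}

\subsection{Close encounters}

We first check that Lemma \ref{lem_hit} applies to the relative position of any two bodies, on any stochastic interval before $\tau$ during which both exist. Contact forces cancel in the equation for the midpoint of a pair. By Lemma \ref{lem_st} (iii)--(iv) and \eqref{Ua}, the drift of the velocity of every body is therefore bounded by $C(L^2+\|\psi\|_{L^\infty}+e)$. By (R2) and \eqref{eint},
\[
\int_0^\tau(\|\psi\|_{L^\infty}+e)^2dt\le4N^{-9\e/8}\ll\theta.
\]
The relative speed is at most $2L^2$. The relative noise is $\sqrt{c\theta}\,dB$, with $c=4$, $3$ or $2$ according to whether none, one or both of the bodies are pairs.

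\begin{proposition}\label{prop_enc}
We have $\bP(\tau<T)\le CN^{-\e}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_ref} and Proposition \ref{prop_mod}, it suffices to estimate the probability that (R3), (R4) or (R5) fails at time $\tau$. Under $\bar P^{\otimes k}$, the positions at a fixed time are independent with bounded densities, by \eqref{reg}.

\medskip
\noindent{\bf Step 1: condition (R3).} Use a time grid of mesh $r_5/L^2$. Let $\mathcal N_{i,m}$ be the number of $j\ne i$ with $|\tilde X_j-\tilde X_i|\le4r_5$ at the $m$-th grid time. Suppose that (R3) fails at $\tau$. Looking at the last grid time before $\tau$, and using (R1), we find that some $\mathcal N_{i,m}$ is at least $N^{\e/10}-1$. For fixed $k$, Proposition \ref{prop_ent} gives
\[
\E\binom{\mathcal N_{i,m}}k\le C_kN^k(r_5^{3k})^{1-\eta}=C_kN^{k\eta}.
\]
Hence $\bP(\mathcal N_{i,m}\ge N^{\e/10}-1)\le C_kN^{-k\e/20}$. Taking $k=60/\e$ and summing over $i$ and $m$, we bound the probability of failure by $C/N$.

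\medskip
\noindent{\bf Step 2: condition (R4), fresh particles.} Use a time grid of mesh $\ell/L^2$. If $i$ and $j$ meet at a time $t\le\tau$, then $|\tilde X_i-\tilde X_j|\le3\ell$ at the last grid time before $t$. By Proposition \ref{prop_ent}, the expected number of meetings up to time $\tau$ is at most
\[
CN^2\frac{L^2}\ell\,\ell^{3(1-\eta)}\le N^{3\e}.
\]
So there are $n$ or more meetings with probability at most $N^{-\e}$. In the same way, a meeting occurs in $[0,2r_6]$ with probability at most $N^{3\e}r_6$.

The probability that two disjoint couples meet within time $2r_6$ of each other is at most
\[
CN^4\,\frac{L^2}\ell\,\frac{L^2r_6}\ell\,\ell^{6(1-\eta)}\le N^{5\e}r_6.
\]
The probability that a meeting occurs within distance $r_4$ of a third particle, fresh until that time, is at most
\[
CN^3\frac{L^2}\ell(\ell^3r_4^3)^{1-\eta}\le N^{3\e-1/20}.
\]
This last event includes simultaneous meetings with a common particle.

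\medskip
\noindent{\bf Step 3: condition (R4), non-fresh particles.} Outside the events of Step 2, condition (R4) can fail in only one way. Two particles $i,j$ meet at a time $\tau>2r_6$, within distance $r_6$ of a particle $k$ which ceased to be fresh before time $\tau-2r_6$.

Choose $t_m=mr_6$ with $\tau\in[t_m+r_6,t_m+2r_6]$. At time $t_m$, the particle $k$ is not fresh, while $i$ and $j$ are fresh and within distance $5L^2r_6$ of it. For each fixed $m$, the set of triples with this property is $\cF_{t_m}$-measurable. On $\{t_m<\tau\}$, by \eqref{count}, it has at most
\[
Cn\big(N^{1+\e/10}L^6r_6^3\big)^2\le N^{2+5\e}r_6^6
\]
elements. By Lemma \ref{lem_hit} (i), for each of them the conditional probability that $i$ and $j$ meet during $[t_m+r_6,\tau]$ is at most $N^\e\ell^2r_6^{-3}$. Summing over the $O(1/r_6)$ values of $m$ gives the bound $CN^{8\e}r_6^2$.

\medskip
\noindent{\bf Step 4: condition (R5).} Suppose that (R4) holds at $\tau$ and that (R5) fails. The failure cannot be caused by the creation of a body. Indeed, a new pair satisfies (R5) by (R4). A newly released particle is at distance $r_2$ from its partner, at least $r_3/2$ from the other single bodies, and at least $r_5/2$ from the pairs.

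Hence there are two bodies, existing just before $\tau$, whose distance reaches the corresponding threshold $r$ at time $\tau$. Label them so that the first is not fresh and was created no earlier than the second. The time $\sigma<\tau$ of this creation is one of at most $3n$ stopping times.

For each such creation, we apply Lemma \ref{lem_hit} from time $\sigma$ to the new body and each other body present at that time. The table lists the threshold $r$ and a lower bound $d_0$ for the distance at time $\sigma$.
\[
\begin{array}{ll|ccc}
\text{new body}&\text{other body}&r&d_0&r^2/d_0^3\\\hline
\text{pair}&\text{single}&r_3&r_4&N^{-1/20}\\
\text{pair}&\text{pair}&r_5&r_6/2&8N^{-1/15}\\
\text{released}&\text{single, not the partner}&r_1&r_3/2&8N^{-1/4}\\
\text{released}&\text{pair}&r_3&r_5/2&8N^{-1/10}
\end{array}
\]
In each row, the distances $d$ to the other bodies satisfy $\sum d^{-3}\le N^{5\e}d_0^{-3}$. For the non-fresh bodies, this holds because there are at most $2n$ of them. Fresh bodies occur only in the rows with $d_0\le r_5$. For them, (R3) and \eqref{count} give $\sum d^{-3}\le CLN^{\e/10}d_0^{-3}$. By Lemma \ref{lem_hit} (ii), the conditional probability of a hit in one of these four cases is at most $CN^{7\e-1/20}$.

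There remains the case of two former partners. Their distance reaches $r_2$ for the first time at $\sigma$, so it has nonnegative derivative there. By Lemma \ref{lem_hit} (iii), it returns to $r_1$ with conditional probability at most $N^{2\e}(r_1/r_2)^2=N^{2\e-1/10}$.

Summing over the creations, we bound the probability of failure by $CN^{11\e-1/20}=CN^{-4\e}$. All the bounds in Steps 1--4 are $O(N^{-\e})$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}: Brownian regime}

On $\{\tau=T\}$, we have $Z_i=\tilde Z_i$ on $[0,T]$ for all but at most $2n$ indices. By exchangeability and Proposition \ref{prop_enc},
\[
\bP\big(Z_i\ne\tilde Z_i\text{ for some }i\le k\big)\le CN^{-\e}+\frac{2kn}N.
\]
Pinsker's inequality and Proposition \ref{prop_ent} give $\|\tilde P^k-\bar P^{\otimes k}\|_{\rm TV}\le\sqrt k\,N^{-\e/2}$. This proves \eqref{tv} for $k\le N^\e$. For larger $k$ the estimate is trivial.

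We prove (i) and (ii) on the event that $\tau=T$ and all the conditions also hold at time $T$. The proofs of Propositions \ref{prop_mod} and \ref{prop_enc} estimate the probability of a failure at time $\tau$, so this event has probability at least $1-CN^{-\e}$. Statement (ii) follows from (R4) and (R5).

For (i), we use \eqref{upsi} to write
\[
u^N-u=\psi+O(L\lambda^2)+\sum_{j\in\cI}\Big(u_j+\frac1N\cO_\lambda(\cdot-X_j)F_j\Big)+\sum_{I\text{ not fresh}}u_I.
\]
Each term of the first sum has $L^2(\R^3)$ norm at most $Ca_*\lambda^{1/2}/N$. Outside $B(X_j,16R)$, this follows from Lemma \ref{lem_st} (iii) and \eqref{oseen}. Inside, it follows from H\"older's inequality, \eqref{oseen}, and the Sobolev bound $\|u_I\|_{L^6}\le Ca_IN^{-1/2}$. The Sobolev bound also controls the second sum. Thus, for every unit ball $K$,
\[
\|u^N-u\|_{L^2(K)}\le C\Big(\|\psi\|_{L^\infty}+\lambda^{1/2}(1+a_*)+nN^{-1/2}(a_*+\mathsf a)\Big).
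\]
By (R2), \eqref{eint} and \eqref{Ua}, the right side has $L^2(0,T)$ norm at most $CL^2N^{-\e/4}\le CN^{-\e/5}$. This proves (i). \qed

\subsection{Proof of Theorem \ref{thm2}: vanishing noise regime}

Let $\bar\mu^N_t=\frac1N\sum_i\delta_{\bar Z_i(t)}$. On $\{\tau=T\}$, estimate \eqref{close} gives ${\rm d}_{\rm BL}(\mu^N_t,\bar\mu^N_t)\le\lambda+4n/N$.

The empirical measure of $N$ independent samples from a law on $\R^6$ with bounded third moment is at expected $1$-Wasserstein distance $O(N^{-1/6})$ from that law \cite[Theorem 1]{FG15}. Together with Propositions \ref{prop_enc} and \ref{prop_lim}, this yields
\[
\E\,{\rm d}_{\rm BL}(\mu^N_t,f^0(t))\le C\big(\lambda+N^{-\e}+N^{-1/6}+\sqrt\theta\big)\le C\sqrt\theta,
\]
because $\sqrt\theta\ge N^{-\e/20}$. The bound on the fluid velocity follows from Theorem \ref{thm1} (i), Proposition \ref{prop_lim} and the Sobolev inequality. \qed

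\appendix

\section{Well-posedness and stability for the limit equations}\label{app}

The arguments below are standard; compare \cite{Ham98,Hof18b,Loe06}. We include them because we need bounds that are uniform in $\theta$.

\begin{proposition}\label{prop_lim}
Assume \eqref{init}. For every $\theta\in[0,1]$ and $T>0$, the system \eqref{lim} has a unique regular solution on $[0,T]$. It satisfies \eqref{reg}, and
\[
\sup_{t\le T}\Big({\rm d}_{\rm BL}(f^\theta(t),f^0(t))+\|\nabla(u^\theta-u^0)(t)\|_{L^2}\Big)\le C\sqrt\theta.
\]
\end{proposition}

\begin{proof}
{\bf Gaussian bound.} Given $u\in L^\infty(0,T;W^{1,\infty})$, let $f$ be the law of \eqref{mckean}. The maximum principle gives $\|f(t)\|_{L^\infty}\le Ae^{3t}$. It also gives
\begin{equation}\label{gauss}
f(t,x,v)\le A\exp\Big(\int_0^t\big(3+(|g|+\|u\|_{L^\infty})^2\big)ds-\kappa e^{-2t}(|x|^2+|v|^2)\Big),
\end{equation}
since the right side is a supersolution for $\theta\le1$ and $\kappa\le1/2$.

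\medskip
\noindent{\bf The Brinkman problem.} Let $f$ have a Gaussian upper bound, and set $\rho=\int f\,dv$ and $j=\int vf\,dv$. By the Lax--Milgram theorem, the equation $-\Delta U+\nabla p+\rho U=j$ has a unique solution $U[f]\in\cV$. Since $j-\rho U\in L^1\cap L^6$, the norm $\|U[f]\|_{W^{1,\infty}}$ is controlled by the Gaussian bound.

Let $Z^1,Z^2$ be random variables whose densities $f_1,f_2$ have such bounds. Put $\zeta=U[f_1]-U[f_2]$ and $w^k=V^k-U[f_2](X^k)$. Testing both equations with $\zeta$ gives
\begin{align*}
\|\nabla\zeta\|_{L^2}^2&\le\E\big[w^1\cdot\zeta(X^1)-w^2\cdot\zeta(X^2)\big]\\
&\le\E\Big[|w^1-w^2|\big(|\zeta(X^1)|+|\zeta(X^2)|\big)+\min\{|w^1|,|w^2|\}\,|\zeta(X^1)-\zeta(X^2)|\Big].
\end{align*}
We use the inequality
\[
|\zeta(x)-\zeta(y)|\le C|x-y|\big(\mathsf M|\nabla\zeta|(x)+\mathsf M|\nabla\zeta|(y)\big),
\]
where the maximal operator $\mathsf M$ is bounded on $L^2$. Together with the Sobolev inequality and the Gaussian bounds, it yields
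\begin{equation}\label{loep}
\|\nabla(U[f_1]-U[f_2])\|_{L^2}^2\le C\,\E|Z^1-Z^2|^2.
\end{equation}

\medskip
\noindent{\bf Local existence and stability.} Let $Z^1,Z^2$ solve \eqref{mckean} with the same initial datum and Brownian motion, with fields $u_1,u_2$ bounded in $\cV\cap W^{1,\infty}$, and with intensities $\theta_1,\theta_2$. By \eqref{gauss} and the Sobolev inequality,
\begin{equation}\label{coup}
\E|Z^1-Z^2|^2(t)\le C\int_0^t\|\nabla(u_1-u_2)\|_{L^2}^2ds+C\big(\sqrt{\theta_1}-\sqrt{\theta_2}\big)^2.
\end{equation}
By \eqref{gauss}, on a short time interval the map $u\mapsto U[f]$ preserves the set $\{\|u\|_{W^{1,\infty}}\le C_1\}$ for a suitable $C_1$. By \eqref{loep} and \eqref{coup}, it is a contraction in $L^\infty_t\cV$ on this set. This gives a local regular solution, which extends as long as $\|u\|_{W^{1,\infty}}$ stays bounded. Once this norm is bounded uniformly in $\theta$, the same two estimates and Gr\"onwall's lemma give uniqueness and the stated stability bound.

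\medskip
\noindent{\bf Global bounds.} Let $M_k=\iint|v|^kf\,dxdv$. Testing the Stokes equation with $u$ gives
\[
2\|\nabla u\|_{L^2}^2+\iint|v-u|^2f\,dxdv\le M_2,\qquad\iint v\cdot(u-v)f\,dxdv\le0.
\]
The second inequality implies that $M_2$ is bounded on $[0,T]$. The first then bounds $\|u\|_{L^6}$ and $\|S\|_{L^1}$.

Since $f$ is bounded, $\int|v|^lf\,dv\le C(\int|v|^kf\,dv)^{(l+3)/(k+3)}$ for $0\le l\le k$. Hence
\[
M_k'\le C(1+M_k)+C\|u\|_{L^{k+3}}M_k^{\frac{k+2}{k+3}}.
\]
Taking $k=3$ bounds $M_3$, and therefore $S$ in $L^1\cap L^{3/2}$. It follows that $u=\cO\star S$ is bounded in $L^{16}$. Taking $k=13$ then bounds $S$ in $L^1\cap L^4$, and thus $u$ in $W^{1,\infty}$. All these bounds are uniform in $\theta\in[0,1]$. With \eqref{gauss}, they prove \eqref{reg} and global existence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDGR18} E. Bernard, L. Desvillettes, F. Golse, and V. Ricci. A derivation of the Vlasov--Stokes system for aerosol flows from the kinetic theory of binary gas mixtures. \emph{Kinet. Relat. Models}, 11, 2018.

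\bibitem{BDJ24} D. Bresch, M. Duerinckx, and P.-E. Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

\bibitem{BJS22} D. Bresch, P.-E. Jabin, and J. Soler. A new approach to the mean-field limit of Vlasov--Fokker--Planck equations. arXiv:2203.15747.

\bibitem{BJW23} D. Bresch, P.-E. Jabin, and Z. Wang. Mean field limit and quantitative estimates with singular attractive kernels. \emph{Duke Math. J.}, 172, 2023.

\bibitem{CP83} R. Caflisch and G. C. Papanicolaou. Dynamic theory of suspensions with Brownian effects. \emph{SIAM J. Appl. Math.}, 43, 1983.

\bibitem{CH20} K. Carrapatoso and M. Hillairet. On the derivation of a Stokes--Brinkman problem from Stokes equations around a random array of moving spheres. \emph{Comm. Math. Phys.}, 373, 2020.

\bibitem{CJ25} Y.-P. Choi and J. Jung. A unified relative entropy framework for macroscopic limits of Vlasov--Fokker--Planck equations. arXiv preprint, October 2025.

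\bibitem{DGR08} L. Desvillettes, F. Golse, and V. Ricci. The mean-field limit for solid particles in a Navier--Stokes flow. \emph{J. Stat. Phys.}, 131, 2008.

\bibitem{DJ26} M. Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem{FW26} X. Feng and Z. Wang. Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations. arXiv:2609.08640.

\bibitem{FLR21} F. Flandoli, M. Leocata, and C. Ricci. The Navier--Stokes--Vlasov--Fokker--Planck system as a scaling limit of particles in a fluid. \emph{J. Math. Fluid Mech.}, 23, 2021.

\bibitem{FG15} N. Fournier and A. Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. \emph{Probab. Theory Related Fields}, 162, 2015.

\bibitem{GJV04} T. Goudon, P.-E. Jabin, and A. Vasseur. Hydrodynamic limit for the Vlasov--Navier--Stokes equations, I and II. \emph{Indiana Univ. Math. J.}, 53, 2004.

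\bibitem{Gra19} P. Grass. \emph{Microscopic derivation of Vlasov equations with singular potentials}. PhD thesis, LMU M\"unchen, 2019.

\bibitem{Ham98} K. Hamdache. Global existence and large time behaviour of solutions for the Vlasov--Stokes equations. \emph{Japan J. Indust. Appl. Math.}, 15, 1998.

\bibitem{HJ15} M. Hauray and P.-E. Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 48, 2015.

\bibitem{Hil18} M. Hillairet. On the homogenization of the Stokes problem in a perforated domain. \emph{Arch. Ration. Mech. Anal.}, 230, 2018.

\bibitem{HSa23} M. Hillairet and L. Sabbagh. Global solutions to coupled (Navier--)Stokes Newton systems in $\R^3$. \emph{Asymptot. Anal.}, 132, 2023.

\bibitem{Hof18} R. M. H\"ofer. Sedimentation of inertialess particles in Stokes flows. \emph{Comm. Math. Phys.}, 360, 2018.

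\bibitem{Hof18b} R. M. H\"ofer. The inertialess limit of particle sedimentation modeled by the Vlasov--Stokes equations. \emph{SIAM J. Math. Anal.}, 50, 2018.

\bibitem{HMS25} R. M. H\"ofer, A. Mecherbet, and R. Schubert. Derivation of the monokinetic Vlasov--Stokes equations. arXiv preprint, 2025.

\bibitem{HS1} R. M. H\"ofer and R. Schubert. Sedimentation of particles with very small inertia I: convergence to the transport-Stokes equation. arXiv preprint, 2023.

\bibitem{HS2} R. M. H\"ofer and R. Schubert. Sedimentation of particles with very small inertia II: derivation, Cauchy problem and hydrodynamic limit of the Vlasov--Stokes equation. arXiv preprint, 2023.

\bibitem{JTT18} J.-F. Jabir, D. Talay, and M. Toma\v sevi\'c. Mean-field limit of a particle approximation of the one-dimensional parabolic-parabolic Keller--Segel model without smoothing. \emph{Electron. Commun. Probab.}, 23, 2018.

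\bibitem{LP17} D. Lazarovici and P. Pickl. A mean field limit for the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.}, 225, 2017.

\bibitem{Loe06} G. Loeper. Uniqueness of the solution to the Vlasov--Poisson system with bounded density. \emph{J. Math. Pures Appl.}, 86, 2006.

\bibitem{Mec19} A. Mecherbet. Sedimentation of particles in Stokes flow. \emph{Kinet. Relat. Models}, 12, 2019.

\bibitem{NN26} P. T. Nam and T. T. Nguyen. Propagation of chaos with singular potentials: a weighted duality approach. arXiv:2611.25687.

\bibitem{Ser20} S. Serfaty. Mean field limit for Coulomb-type flows. With an appendix by M. Duerinckx and S. Serfaty. \emph{Duke Math. J.}, 169, 2020.

\bibitem{Szn91} A.-S. Sznitman. Topics in propagation of chaos. In \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIX}, Lecture Notes in Math. 1464. Springer, 1991.

\end{thebibliography}

\end{document}
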